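\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem*{def*}{Definition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\C}{\mathcal C}
\newcommand{\Cp}{\mathcal C_{+1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\oo}{\mathfrak o}
\newcommand{\ii}{\mathfrak i}
\newcommand{\ee}{\mathfrak e}
\newcommand{\ot}{\otimes}
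\newcommand{\wh}{\widehat}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\len}{len}

\begin{document}

\title[Functor morphing in natural characteristic]{Functor morphing in natural characteristic and the strong Artinian conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Functor morphing stratifies the complex representations of automorphism groups of finite modules by additive functors. We construct such a stratification for generic representations in natural characteristic, determine its layers, and show that it gives the Krull filtration. For finite fields this proves the strong forms of the Artinian conjecture due to Powell and to Djament. We deduce an exact formula for the dimensions of the values of any finitely generated functor.
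\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Representations of general linear groups over a finite ring are best studied in all ranks at once. Crisp, Meir and Onn \cite{CMO} turned this principle into a reduction procedure for the automorphism group of any finite module $M$. An irreducible complex representation of that group occurs in the permutation representation on $F(M)$ for a unique smallest additive functor $F$, and it is then determined by an irreducible representation of $\Aut(F)$. They call this passage \emph{functor morphing}. It sorts the representations into layers indexed by $F$, each of which is independent of $M$ once $M$ is large.

\smallskip

The procedure relies on semisimplicity, and in natural characteristic the picture changes. The permutation module $\F_2[\F_2^d]$, for instance, has all exterior powers of $\F_2^d$ as subquotients, so its length is unbounded. The usual way to organise such modules is to regard them as functors of $M$, that is, as \emph{generic representations} in the sense of Kuhn \cite{K1}. Three questions arise.
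\begin{enumerate}
\item[(a)] Is the category of these functors still stratified by the additive ones, and what are the layers?
\item[(b)] Which objects replace the irreducible representations, and what do they morph to?
\item[(c)] How does the dimension of a finitely generated functor depend on $M$?
\end{enumerate}

Over a finite field these questions have a long history. Lannes and Schwartz conjectured, in connection with the Steenrod algebra, that finitely generated functors are noetherian. In its dual form this is the \emph{Artinian conjecture}. It was proved by Putman--Sam \cite{PS} and Sam--Snowden \cite{SS} with Gr\"obner methods, which do not describe the subfunctors. Powell \cite{P1} and Djament \cite{D1} had proposed stronger conjectures that do, culminating in a description of the whole Krull filtration. We prove these conjectures, and answer (a), (b) and (c) for all finite rings of prime power order.

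\smallskip

Let $R$ be a finite ring whose order is a power of a prime $p$, and let $M_1,\dots,M_k$ be non-isomorphic finite indecomposable $R$-modules. Following \cite{CMO}, let $\C$ be the category of finite direct sums of the $M_i$, and let $\Cp$ be the category of additive functors from $\C$ to finite abelian groups. The latter is equivalent to the category of finite $\End_R(\bigoplus M_i)$-modules, and its projective objects are the functors $h_V=\Hom_R(V,-)$. We write $\len F$ for the length of $F\in\Cp$, and $G\preccurlyeq F$ if $G$ is isomorphic to a subquotient of $F$.

Let $K$ be a field and let $\cF$ be the category of \emph{all} functors from $\C$ to $K$-vector spaces. Each $F\in\Cp$ has a linearisation $KF\in\cF$, whose value at $M$ is the permutation representation of $\Aut_R(M)$ on $F(M)$.

\subsection{Main results}

The values of $Kh_V$ are group algebras of abelian groups. For a subfunctor $N\subseteq h_V$ let $I_N$ be the kernel of $Kh_V\to K(h_V/N)$, and call the isomorphism class of $h_V/N$ the \emph{cotype} of $N$. By Yoneda's lemma, an element $x\in T(V)$ of a functor $T\in\cF$ is a morphism $Kh_V\to T$. We say that a subfunctor of $Kh_V$ \emph{kills} $x$ if it lies in the kernel of this morphism.

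Call a set $\Sigma$ of isomorphism classes in $\Cp$ \emph{closed} if it is closed under subquotients. Let $\cF_\Sigma$ be the full subcategory of functors each of whose elements is killed by a finite product of ideals $I_N$ with cotypes in $\Sigma$. We write $\cF_{\preccurlyeq F}$, $\cF_{\prec F}$ and $\cF_n$ when $\Sigma$ consists of the subquotients of $F$, the proper subquotients of $F$, and the functors of length at most $n$, respectively. These subcategories are localising, and every finitely generated functor lies in some $\cF_n$.

To describe the layers we use the category $\cG_F$ of pairs $(V,N)$ with $N\subseteq h_V$ of cotype $F$. A functor $X$ from $\cG_F$ to vector spaces gives an object of $\cF$ by
\[
\omega X(V)=\bigoplus_{N}X(V,N);
\]
see \S\ref{subsec:G}. We call $X$ \emph{analytic} if each element of each $X(V,N)$ is killed by a power of $I_N$, and denote the category of analytic functors by $\cA_F$.

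\begin{thmABC}\label{thm:A}
For every field $K$, the functor $\omega$ induces equivalences of categories
\[
\cA_F\;\simeq\;\cF_{\preccurlyeq F}/\cF_{\prec F},
\qquad\qquad
\prod_{\len F=n}\cA_F\;\simeq\;\cF_n/\cF_{n-1}.
\]
If $\operatorname{char}K\neq p$, then $\cA_F$ is equivalent to the category of $K$-representations of $\Aut(F)$. If $\operatorname{char}K=p$, it is the category of all locally finite functors on $\cG_F$.
\end{thmABC}

In characteristic $p$ the filtration has an intrinsic meaning. Recall Gabriel's \emph{Krull filtration} \cite{Ga}: $\cK_{-1}=0$, and $\cK_n$ is the preimage of the localising subcategory of $\cF/\cK_{n-1}$ generated by the simple objects. The \emph{Krull dimension} of $T$ is the least $n$ with $T\in\cK_n$.

\begin{thmABC}\label{thm:B}
If $\operatorname{char}K=p$, then $\cK_n=\cF_n$ for all $n$. In particular, $KF$ has Krull dimension $\len F$.
\end{thmABC}

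When $R=K=\F_q$, Theorems \ref{thm:A} and \ref{thm:B} together are Djament's \emph{conjecture artinienne extr\^emement forte}, and they imply Powell's conjecture; see \S\ref{ex:fields}.

A non-zero finitely generated functor is \emph{critical} if all its proper quotients have smaller Krull dimension. These functors take the place of the irreducible representations.

\begin{thmABC}\label{thm:C}
Let $K$ be algebraically closed of characteristic $p$. To each $F\in\Cp$, each irreducible representation $\rho$ of $\Aut(F)$ and each simple functor $L\in\cF$ there is attached a critical functor $\omega(\rho\boxtimes L)$ of Krull dimension $\len F$. Every critical functor has a non-zero subfunctor in common with $\omega(\rho\boxtimes L)$ for exactly one triple $(F,\rho,L)$, up to isomorphism. Every finitely generated functor has a finite filtration with critical quotients.
\end{thmABC}

\begin{def*}[Functor morphing in natural characteristic]
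The functor morphing of a critical functor $T$ is the assignment $T\leadsto(F,\rho,L)$ given by Theorem \ref{thm:C}.
\end{def*}

The pair $(F,\rho)$ is the kind of datum found in \cite{CMO}. The polynomial functor $L$ has no counterpart in characteristic zero. It is responsible for the polynomial coefficients in the next theorem.

\begin{thmABC}\label{thm:D}
Let $K$ be any field and let $T\in\cF_n$ be finitely generated. There are polynomials $f_F\in\Q[a_1,\dots,a_k]$, indexed by the classes of length at most $n$ in $\Cp$, such that
\[
\dim T(M)=\sum_{F}f_F(a_1,\dots,a_k)\,|F(M)|
\qquad\text{for every } M=M_1^{a_1}\oplus\dots\oplus M_k^{a_k},\quad a_i\ge0 .
\]
\end{thmABC}

For $R=\F_q$ this reads $\dim T(\F_q^d)=\sum_j f_j(d)\,q^{jd}$. In \S\ref{ex:incidence} we apply it to the $p$-ranks of inclusion matrices of subspaces.

\smallskip

The proofs treat the $I_N$ as if they were prime ideals. Multiplying by suitable products of them separates the components of an element of $\omega X$, which determines the subfunctors of $\omega X$ up to lower layers (\S\ref{sec:blocks}). Distinct $I_N$ satisfy a Chinese remainder theorem up to lower layers, with error terms given by the homology of finite abelian groups (\S\ref{sec:CRT}). The noetherian property is not assumed, and we obtain a new proof of it in Corollary \ref{cor:noeth}.

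\subsection{Context and related works}

\subsubsection{Generic representations}
Over a finite field, the categories $\cG_F$, the functor $\omega$ and the statement of Theorems \ref{thm:A} and \ref{thm:B} as a conjecture are due to Djament \cite{D1}. Extending a simplicity theorem of Powell, he proved a weak form for $q=2$, in which the lower Krull layers are replaced by functors that are nilpotent for a certain endofunctor of $\cF$. Our Lemma \ref{lem:isolate} plays the role of these simplicity theorems. The further cases of the conjectures that we know of concern $q=2$ and $n\le3$ \cite{P2,P3,D2}. See \cite{D3} for a survey. To our knowledge the conjectures were open for every $q$.

The results of \cite{SS} imply that $\dim T(\F_q^d)$ is an exponential polynomial in $d$ for large $d$. Theorem \ref{thm:D} shows that only powers of $q$ occur as bases, and that the formula is exact from $d=0$ on. The functions annihilated by our products of ideals are the solutions of partial difference equations. Group cohomology was used to analyse such equations, on compact abelian groups, by Austin \cite{Au}.

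\subsubsection{Functor morphing}
The indexing of layers by $\Cp$, the order $\preccurlyeq$ and the use of generic points follow \cite{CMO}; the image of functor morphing in characteristic zero is studied in \cite{Me}. When $\operatorname{char}K\ne p$, results of the form of Theorems \ref{thm:A} and \ref{thm:D} are due to Kuhn \cite{K2} for finite fields and to Djament--Gaujal \cite{DG} for finite rings, and we claim no novelty in that case.

Throughout we work with functors, so the groups $\Aut_R(M)$ come with an action of all module homomorphisms. We do not treat sequences of representations that are functorial only for injections.

\section{Annihilators and the subcategories $\cF_\Sigma$}\label{sec:ann}

\subsection{Boxes}
For $A\in\Cp$ we write $[a]$ for the basis element of $KA(V)$ given by $a\in A(V)$. Thus $[a][b]=[a+b]$ and $1=[0]$. For $N\subseteq A$ let $I_N$ be the kernel of $KA\to K(A/N)$. Sums and products of ideals are formed objectwise and are again subfunctors. Since $I_{N+N'}=I_N+I_{N'}$, we have
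\begin{equation}\label{eq:sum}
I_{N+N'}^{2m}\subseteq I_N^m+I_{N'}^m .
\end{equation}

The value at $V'$ of a product $J=I_{N_1}\cdots I_{N_r}\subseteq Kh_V$ is spanned by the \emph{boxes}
\[
[\phi]\prod_{j=1}^r([b_j]-1)=\sum_{S\subseteq\{1,\dots,r\}}(-1)^{r-|S|}\Bigl[\phi+\sum_{j\in S}b_j\Bigr],
\qquad \phi\in h_V(V'),\ b_j\in N_j(V').
\]
We call $J$ a \emph{$\Sigma$-product} if all the $N_j$ have cotype in $\Sigma$. Repetitions are allowed, and the empty product is $Kh_V$.

For $x\in T(V)$ and $\xi=\sum c_\phi[\phi]$ put $\xi x=\sum c_\phi T(\phi)x$, and let $Jx\subseteq T$ be the image of $J$. This is not a module structure, because the product in $Kh_V$ comes from addition of morphisms. However, $JJ'\subseteq J$, so $JJ'$ kills $x$ whenever $J$ does.

All boxes come from a single one. Choose $U_j\in\C$ and $\beta_j\in N_j(U_j)$ such that $\beta_j^*\colon h_{U_j}\to N_j$ is surjective. Put $W=V\oplus U_1\oplus\dots\oplus U_r$, and regard the inclusion $\iota$ and the $\beta_j$ as maps $V\to W$. The \emph{universal box} is
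\[
\square=[\iota]\prod_j([\beta_j]-1)\in J(W).
\]
A morphism $\Psi=(\phi,\psi_1,\dots,\psi_r)\colon W\to V'$ sends it to $[\phi]\prod_j([\psi_j\beta_j]-1)$, and every box is of this form.

A morphism $\phi\colon V\to V'$ induces $\phi^*\colon h_{V'}\to h_V$. For $N\subseteq h_V$ put $\phi_*N=(\phi^*)^{-1}(N)$, so that $\phi^*$ induces an injection
\begin{equation}\label{eq:inj}
h_{V'}/\phi_*N\hookrightarrow h_V/N .
\end{equation}
Neither $\phi_*N$ nor this injection changes when an element of $N(V')$ is added to $\phi$. The algebra map $Kh_{V'}\to Kh_V$ sends $I_{\phi_*N}$ into $I_N$. Hence
\begin{equation}\label{eq:transfer}
I_{N_1}\cdots I_{N_r}\,x=0\quad\Longrightarrow\quad I_{\phi_*N_1}\cdots I_{\phi_*N_r}\,(\phi x)=0 .
\end{equation}

\subsection{The subcategories}
A functor $L$ is \emph{polynomial} if there is an $m$ such that $I_{h_V}^{m}$ kills $L(V)$ for all $V$. We call it \emph{finite} if, in addition, its values are finite dimensional. The standard properties of these functors are recalled in Appendix \ref{app}.

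\begin{proposition}\label{prop:loc}
Let $\Sigma$ be closed.
\begin{enumerate}
\item The elements of a functor that are killed by a $\Sigma$-product form a subfunctor.
\item The subcategory $\cF_\Sigma$ is localising.
\item If $F\in\Sigma$ and $L$ is polynomial, then $KF\ot L\in\cF_\Sigma$.
\item Every finitely generated functor lies in some $\cF_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $Jx=0$ and $J'y=0$, then $JJ'(x+y)=0$. Stability under morphisms follows from \eqref{eq:inj} and \eqref{eq:transfer}.

(2) Only closure under extensions needs an argument. Suppose that $T'\subseteq T$ and $T/T'$ lie in $\cF_\Sigma$, and let $x\in T(V)$. Choose a $\Sigma$-product $J$ with $Jx\subseteq T'$, and let $\square\in J(W)$ be its universal box. The element $\square x\in T'(W)$ is killed by a $\Sigma$-product $\prod_iI_{N_i'}\subseteq Kh_W$. Write $h_W=h_V\oplus\bigoplus_jh_{U_j}$ and put $N_i''=N_i'\cap h_V$. Then $h_V/N_i''$ embeds in $h_W/N_i'$, so $J''=\prod_i I_{N_i''}$ is a $\Sigma$-product. For $c_i\in N_i''(V')$ and $\Psi=(\phi,\psi_1,\dots,\psi_r)$ we have
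\[
0=\Bigl([\Psi]\prod_i([c_i]-1)\Bigr)(\square x)=\Bigl([\phi]\prod_i([c_i]-1)\prod_j([\psi_j\beta_j]-1)\Bigr)x .
\]
Hence $J''J$ kills $x$.

(3) Let $a\in F(V)$ and let $N$ be the kernel of the corresponding map $h_V\to F$. Its cotype lies in $\Sigma$. For a box $\xi\in I_N^m$ based at $\phi$ we have $\xi([a]\ot y)=[\phi a]\ot\xi y$, which vanishes for large $m$. Now apply (1).

(4) Take $F=h_V$ and $L=K$ in (3).
\end{proof}

\section{The categories $\cA_F$ and the subfunctors of $\omega X$}\label{sec:blocks}

\subsection{The category $\cG_F$}\label{subsec:G}
A morphism $(V,N)\to(V',N')$ in $\cG_F$ is a map $\phi\colon V\to V'$ with $\phi_*N=N'$. Since both cotypes are $F$, the injection \eqref{eq:inj} is then an isomorphism. For a functor $X$ on $\cG_F$, a map $\phi\colon V\to V'$ acts on the summand $X(V,N)$ of $\omega X(V)$ by $X(\phi)$ if \eqref{eq:inj} is an isomorphism, and by zero otherwise. A composite of injections is bijective exactly when both factors are, so $\omega X$ is a functor. Clearly $\omega$ is exact and commutes with direct sums. We call the elements of the summands $X(V,N)$ \emph{homogeneous}.

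By \eqref{eq:transfer}, a functor generated by homogeneous elements $x\in X(V,N)$ that are killed by powers of $I_N$ is analytic. The category $\cA_F$ is closed under subobjects, quotients and direct sums.

Fix a projective cover $h_Q\to F$, corresponding to $a_0\in F(Q)$. Its kernel $N_0$ consists of radical morphisms. Every surjection onto $F$ from a projective object is isomorphic to the sum of this cover and a zero map. Hence every object of $\cG_F$ is isomorphic to
\[
\wh V=(Q\oplus V,\;N_0\oplus h_V)
\]
for some $V\in\C$. The morphisms $\wh V\to\wh{V'}$ are the matrices
\begin{equation}\label{eq:matrix}
\phi=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}\colon Q\oplus V\to Q\oplus V'
\qquad\text{with } \gamma a_0=0 \text{ and } \alpha a_0=g_\phi a_0 \text{ for some } g_\phi\in\Aut(F).
\end{equation}
Here $g_\phi$ is unique and $\gamma$ is radical. Let $\overline\C$ be the quotient of $\C$ by its radical, and view $\Aut(F)$ as a category with one object. Then $\phi\mapsto(g_\phi^{-1},\overline\delta)$ defines a full and essentially surjective functor
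\[
\pi\colon\cG_F\to\Aut(F)\times\overline\C .
\]
For a representation $\rho$ of $\Aut(F)$ and a functor $L$ on $\overline\C$, let $\rho\boxtimes L$ be the pullback along $\pi$ of their tensor product. Note that $\cG_0=\C$ and $\cA_0=\cF_0$.

\begin{proposition}\label{prop:AF}\quad
\begin{enumerate}
\item A finitely generated $X\in\cA_F$ has finite length, and $V\mapsto X(\wh V)$ is a finite functor on $\C$. In particular, $\cA_F$ is locally finite.
\item If $\operatorname{char}K\ne p$, then $\cA_F$ is equivalent to the category of representations of $\Aut(F)$.
\item If $\operatorname{char}K=p$, then the functors $K^{\Hom_{\cG_F}(-,(V,N))}$ are analytic, and so is every locally finite functor on $\cG_F$.
\item If $K$ is algebraically closed of characteristic $p$, then the simple objects of $\cA_F$ are the functors $\rho\boxtimes L$, with $\rho$ irreducible and $L\in\cF$ simple. They are pairwise non-isomorphic.
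\end{enumerate}
\end{proposition}

\begin{proof}
(1) The values of $X$ are finite dimensional, and by \eqref{eq:transfer} there is a single $m$ such that $I_N^m$ kills $X(V,N)$ for all $(V,N)$. Restrict $X$ along $V\mapsto\wh V$, $\delta\mapsto1\oplus\delta$. The result is a finite functor on $\C$, so it has finite length. This restriction is exact and kills no non-zero functor, so $X$ has finite length too.

(2) The ideals $I_N$ are idempotent. So $X$ is analytic if and only if $X(\phi)$ depends only on $\phi$ modulo $N$, that is, only on $g_\phi$. Identifying morphisms with the same $g_\phi$ turns $\cG_F$ into a connected groupoid with group $\Aut(F)$.

(3) Let $f$ be a function on the set of morphisms $(V',N')\to(V,N)$, and let $\xi\in I_{N'}^m$ be a box. The value of $\xi f$ at $\psi$ is zero or is the value of $f$ on the box $\psi\xi$. The latter lies in the $m$-th power of the augmentation ideal of the finite $p$-group $N'(V)$, so it vanishes for large $m$, independently of $\xi$ and $\psi$. This proves the first assertion.

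A linear form $\lambda$ on $X(V,N)$ gives the morphism $y\mapsto(\psi\mapsto\lambda(\psi y))$ from $X$ to the functor just considered. These morphisms separate the elements of $X$. If $X$ has finite length, finitely many of them suffice, and so $X$ is analytic.

(4) We first show that every simple functor on $\cG_F$ factors through $\pi$. Fix $V$, and let $\Lambda$ be the ring of endomorphisms of $Q\oplus V$ that preserve $N_0\oplus h_V$. The matrices with $\alpha a_0=0$, $\gamma a_0=0$ and $\overline\delta=0$ form an ideal $\ee$ of $\Lambda$. It is nilpotent, because only the entry $\beta$ survives modulo the radical. Two endomorphisms of $\wh V$ have the same image under $\pi$ exactly when they differ by an element of $\ee$.

We claim that the map of \emph{multiplicative} monoid algebras induced by $\Lambda\to\Lambda/\ee$ has nilpotent kernel. By induction we may assume that $\ee^2=0$. The kernel is spanned by the elements $[\phi+\epsilon]-[\phi]$ with $\epsilon\in\ee$. A product of $m$ such elements equals
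\[
\sum_{S\subseteq\{1,\dots,m\}}(-1)^{m-|S|}\Bigl[\phi_1\cdots\phi_m+\sum_{i\in S}\phi_1\cdots\phi_{i-1}\epsilon_i\phi_{i+1}\cdots\phi_m\Bigr].
\]
This is a box with $m$ sides in the additive $p$-group $\Lambda$, so it is zero for large $m$. The claim follows.

The value of a simple functor at $\wh V$ is zero or a simple module for the monoid $\End(\wh V)$. By the claim, the action of this monoid factors through $\pi$. Any two objects are retracts of a common $\wh V$, so the whole functor factors through $\pi$. Since $K$ is algebraically closed, the simple functors on $\Aut(F)\times\overline\C$ are the tensor products of simple functors on the two factors. They are analytic by (3). Finally, the case $F=0$ shows that $\C$ and $\overline\C$ have the same simple functors.
\end{proof}

\subsection{Subfunctors of $\omega X$}\label{subsec:sub}
From here until Theorem \ref{thm:equiv} we fix closed sets $\Sigma'\subseteq\Sigma$ such that $\Delta=\Sigma\smallsetminus\Sigma'$ is a finite set of $\preccurlyeq$-maximal elements of $\Sigma$. Both pairs in Theorem \ref{thm:A} are of this kind. Put $\cA_\Delta=\prod_{F\in\Delta}\cA_F$, and extend $\omega$ to it additively. Then $\omega$ takes $\cA_\Delta$ into $\cF_\Sigma$.

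Proper subquotients of members of $\Delta$ lie in $\Sigma'$. Maximality also gives the following.
\begin{equation}\label{eq:comax}
\parbox{0.82\textwidth}{If $N\subseteq h_V$ has cotype in $\Delta$ and $N'\neq N$ has cotype in $\Sigma$, then $N'\not\subseteq N$, and $N+N'$ has cotype in $\Sigma'$.}
\end{equation}

\begin{lemma}\label{lem:tf}
For $X\in\cA_\Delta$, the functor $\omega X$ has no non-zero subfunctor in $\cF_{\Sigma'}$.
\end{lemma}

\begin{proof}
Let $0\ne z=\sum_Nx_N\in\omega X(V)$, and let $J=I_{N_1}\cdots I_{N_r}$ be a $\Sigma'$-product with universal box $\square$. Put $\phi_S=\iota+\sum_{j\in S}\beta_j$. Then
\[
\square z=\sum_{S,N}(-1)^{r-|S|}\phi_Sx_N .
\]
Each $\phi_S$ is a split injection, so $\phi_Sx_N\neq0$ whenever $x_N\ne0$. This element is homogeneous of index $(\phi_S)_*N\subseteq h_W$.

The index determines $(S,N)$. Indeed, its intersection with $h_V$ is $N$. It contains $h_{U_j}$ if and only if $j\notin S$ or $N_j\subseteq N$, and the second possibility is excluded by \eqref{eq:comax}. So there is no cancellation, and $Jz\ne0$.
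\end{proof}

\begin{lemma}\label{lem:isolate}
Let $X\in\cA_\Delta$ and let $T\subseteq\omega X$ be a subfunctor. Let $X_T\subseteq X$ be generated by the homogeneous components of the elements of $T$. Then $T\subseteq\omega X_T$ and $\omega X_T/T\in\cF_{\Sigma'}$.
\end{lemma}

\begin{proof}
The inclusion is clear. Let $z=\sum_Nx_N\in T(V)$, and choose $m$ with $I_N^mx_N=0$ for all $N$. Fix $N$ and put $J=\prod_{N'\ne N}I_{N'}^m$, the product being over the other subfunctors with cotype in $\Delta$. Then $J$ kills all the other components, so $Jx_N=Jz\subseteq T$. The image of $x_N$ in $\omega X/T$ is therefore killed by $J+I_N^m$. By \eqref{eq:sum},
\[
J+I_N^m\supseteq\prod_{N'\neq N}I_{N+N'}^{2m},
\]
and this is a $\Sigma'$-product by \eqref{eq:comax}. The images of the $x_N$ generate $\omega X_T/T$, so Proposition \ref{prop:loc}(1) completes the proof.
\end{proof}

\section{A Chinese remainder theorem and a proof of Theorem \ref{thm:A}}\label{sec:CRT}

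We now show that $\omega$ accounts for the whole layer. The main point is that a product of ideals $I_{N_j}$ behaves like the unit ideal modulo $I_N^m$, with errors that involve only the sums of $N$ with the $N_j$.

\begin{proposition}\label{prop:CRT}
Let $N,N_1,\dots,N_r$ be subfunctors of $A\in\Cp$, let $J=I_{N_1}\cdots I_{N_r}$, and let $m\geq1$. Let $\cS$ be the Serre subcategory of $\cF$ generated by the functors
\[
K\Bigl(A\big/\bigl(N+\textstyle\sum_{j\in S}N_j\bigr)\Bigr)\ot L,
\qquad \varnothing\neq S\subseteq\{1,\dots,r\},\quad L\text{ finite}.
\]
Then the kernel and the cokernel of $J/JI_N^m\to KA/I_N^m$ lie in $\cS$.
\end{proposition}

\begin{proof}
All constructions below are made objectwise and are natural in the object of $\C$. For $B\in\Cp$ let $\ii_B\subseteq KB$ be the augmentation ideal. Put
\[
E=KA/I_N^m,\qquad \Pi=N_1\times\dots\times N_r,\qquad \ii=\ii_{N_1}\ot\dots\ot\ii_{N_r}\subseteq K\Pi .
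\]
The group $\Pi$ acts on $KA$ and on $E$ through the sum map $\Pi\to A$. Multiplication maps $\ii\ot_{K\Pi}KA$ onto $J$, and hence maps $\ii\ot_{K\Pi}E$ onto $J/JI_N^m$. It is therefore enough to treat the composite $\ii\ot_{K\Pi}E\to E$. Its kernel and cokernel are $\Tor_i^{K\Pi}(K\Pi/\ii,E)$ for $i=1$ and $i=0$. We show that these functors lie in $\cS$ for all $i$.

Put $\Pi_S=\prod_{j\in S}N_j$. Tensoring together the two-term complexes $KN_j\to K$ gives an exact sequence of $K\Pi$-modules
\[
0\to K\Pi/\ii\to\bigoplus_{|S|=1}K(\Pi/\Pi_S)\to\bigoplus_{|S|=2}K(\Pi/\Pi_S)\to\dots\to K\to0 .
\]
By the long exact sequences for $\Tor$, it suffices to show that
\[
\Tor_i^{K\Pi}(K(\Pi/\Pi_S),E)=H_i(\Pi_S,E)
\]
lies in $\cS$ for all $i$ and all $S\ne\varnothing$.

Since $KA$ is free over $KN$, the module $E$ has a finite filtration with quotients
\[
I_N^c/I_N^{c+1}\cong K(A/N)\ot(\ii_N^c/\ii_N^{c+1}),\qquad 0\le c<m .
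\]
The second factor is a finite functor on which $\Pi$ acts trivially. So we may replace $E$ by $K(A/N)$.

Let $C_S$ be the kernel of $\Pi_S\to A/N$. It is the stabiliser in $\Pi_S$ of every point of $A/N$. The natural map
\[
K(A/N)\ot H_i(C_S,K)=H_i(C_S,K(A/N))\longrightarrow H_i(\Pi_S,K(A/N))
\]
factors through the $\Pi_S$-coinvariants of the first factor. By Shapiro's lemma, applied to each orbit, it induces an isomorphism
\[
K\Bigl(A\big/\bigl(N+\textstyle\sum_{j\in S}N_j\bigr)\Bigr)\ot H_i(C_S,K)\cong H_i(\Pi_S,K(A/N)).
\]
The functor $H_i(C_S,K)$ is finite by Lemma \ref{lem:poly}, so the left side lies in $\cS$.
\end{proof}

\begin{lemma}\label{lem:primary}
Let $N\subseteq h_V$ have cotype $F\in\Delta$, and let $m\ge1$. There are $X\in\cA_F$ and an epimorphism $Kh_V/I_N^m\to\omega X$ whose kernel lies in $\cF_{\Sigma'}$.
\end{lemma}

\begin{proof}
Let $P$ be the linearisation of $\Hom_{\cG_F}((V,N),-)$. Then $\omega P$ is the quotient of $Kh_V$ by the span of those $[\phi]$ for which \eqref{eq:inj} is not surjective. All vertices of a box in $I_N^m$ have the same $\phi_*N$. So the image of $I_N^m$ in $\omega P$ is $\omega P'$ for some $P'\subseteq P$. The quotient $X=P/P'$ is generated by an element killed by $I_N^m$, and is thus analytic.

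The kernel of $Kh_V/I_N^m\to\omega X$ is spanned by the classes of the discarded $[\phi]$. By \eqref{eq:transfer}, such a class is killed by $I_{\phi_*N}^m$. The cotype of $\phi_*N$ is a proper subfunctor of $F$, so it lies in $\Sigma'$.
\end{proof}

Together with Proposition \ref{prop:AF}, the following theorem proves Theorem \ref{thm:A}.

\begin{theorem}\label{thm:equiv}
The functor $\overline\omega\colon\cA_\Delta\to\cF_\Sigma/\cF_{\Sigma'}$ induced by $\omega$ is an equivalence.
\end{theorem}

\begin{proof}
The functor $\overline\omega$ is exact and commutes with direct sums. It kills no non-zero object, by Lemma \ref{lem:tf}. Hence it is faithful and reflects isomorphisms. By Lemma \ref{lem:isolate}, every subobject of $\overline\omega X$ has the form $\overline\omega X'$ with $X'\subseteq X$.

In particular, the graph of a morphism $\overline\omega X\to\overline\omega Y$ is $\overline\omega Z$ for some $Z\subseteq X\oplus Y$. The projection $Z\to X$ becomes an isomorphism under $\overline\omega$, so it is one. Thus $Z$ is the graph of a morphism $X\to Y$, and $\overline\omega$ is full.

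The essential image of $\overline\omega$ is closed under quotients and direct sums. It remains to show that it contains every functor $T\in\cF_\Sigma$ generated by a single element $x\in T(V)$. The functor $h_V$ has finitely many subfunctors. So for large $m$ the element $x$ is killed by $\prod_NI_N^m$, where $N$ runs over all subfunctors with cotype in $\Sigma$. For $N$ with cotype in $\Delta$, let $J_N$ be this product with the factor $I_N^m$ omitted.

The subfunctor $J_Nx\subseteq T$ is a quotient of $J_N/J_NI_N^m$. By \eqref{eq:comax} and Proposition \ref{prop:loc}(3), the category $\cS$ of Proposition \ref{prop:CRT} is in this case contained in $\cF_{\Sigma'}$. Hence $J_N/J_NI_N^m\cong Kh_V/I_N^m$ in $\cF_\Sigma/\cF_{\Sigma'}$. By Lemma \ref{lem:primary}, $J_Nx$ lies in the essential image, and therefore so does $T'=\sum_NJ_Nx$.

Finally we check that $T/T'\in\cF_{\Sigma'}$. If no $N$ has cotype in $\Delta$, this is clear. Otherwise, note that ideals $\mathfrak a_1,\dots,\mathfrak a_s$ of a commutative ring satisfy
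\[
\prod_{i<j}(\mathfrak a_i+\mathfrak a_j)\subseteq\sum_i\prod_{j\ne i}\mathfrak a_j ,
\]
because each term in the expansion of the left side omits at most one index. Together with \eqref{eq:sum}, this gives
\[
\sum_NJ_N\;\supseteq\;\prod_{N''}I_{N''}^m\cdot\prod_{\{N,N'\}}I_{N+N'}^{2m},
\]
where $N''$ has cotype in $\Sigma'$ and $N\neq N'$ have cotypes in $\Delta$. The right side is a $\Sigma'$-product by \eqref{eq:comax}, and it kills the generator of $T/T'$.
\end{proof}

From now on we write $\cA_n=\prod_{\len F=n}\cA_F$. The results above apply to the pair $\cF_{n-1}\subseteq\cF_n$, with $\cF_{-1}=0$. We will also use the following filtration of $KF\ot L$, for $L$ finite. The elements $[a]\ot y$ for which $a$ generates a subfunctor of $F$ of length at most $j$ span a subfunctor of $KF\ot L$. The successive quotients are the functors $\omega X_j$, for $0\le j\le\len F$, where
\begin{equation}\label{eq:rank}
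X_j(V,N)=\bigoplus_{a\in F(V),\ \ker(h_V\to F)=N}L(V),\qquad \len(h_V/N)=j .
\end{equation}
A fixed power of $I_N$ kills each $X_j(V,N)$, and these spaces are finite dimensional. As in Proposition \ref{prop:AF}(1), $X_j\in\cA_j$ has finite length.

\begin{corollary}[\cite{PS,SS}]\label{cor:noeth}
Every finitely generated functor in $\cF$ is noetherian.
\end{corollary}

\begin{proof}
We prove this for $\cF_n$ by induction on $n$. Let $j\le n$ and let $X\in\cA_j$ be simple. The functor $\omega X$ is generated by one element. By Lemma \ref{lem:isolate} its proper quotients lie in $\cF_{j-1}$, so they are noetherian. Hence $\omega X$ is noetherian. By \eqref{eq:rank}, so is $KF\ot L$ whenever $\len F\le n$ and $L$ is finite.

It remains to treat $Kh_V/I_{N_1}\cdots I_{N_r}$, where the cotypes have length at most $n$. Filter it by the partial products. The quotients have the form $J/JI_N$. By Proposition \ref{prop:CRT}, each of them maps to the noetherian functor $K(h_V/N)$ with noetherian kernel.
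\end{proof}

\section{The Krull filtration and proofs of Theorems \ref{thm:B} and \ref{thm:C}}

In this section $\operatorname{char}K=p$. The characteristic enters through the next lemma, which shows that each layer has quotients in the layer immediately below it.

\begin{lemma}\label{lem:down}
Let $n\geq1$, let $X\in\cA_n$ and let $0\ne T\subseteq\omega X$. There are $Y\in\cA_{n-1}$ and a morphism $\theta\colon\omega X\to\omega Y$ that is non-zero on $T$.
\end{lemma}

\begin{proof}
Choose $0\ne z=\sum_Nx_N\in T(V)$. Choose $N_1\subseteq h_V$, with cotype of length $n-1$, that contains some $N$ with $x_N\ne0$. Then choose a linear form $\lambda$ on $\omega X(V)$ that is non-zero on $\sum_{N\subset N_1}x_N$.

The functor $L=K^{\Hom(-,V)}$ lies in $\cF_0$, by Proposition \ref{prop:AF}(3) with $F=0$. The form $\lambda$ defines a morphism $\varepsilon\colon\omega X\to L$ by $\varepsilon(y)(\psi)=\lambda(\psi y)$. Put $Y(U,N')=L(U)$, which defines an object of $\cA_{n-1}$. For $x\in X(U,N)$ let $\theta(x)\in\omega Y(U)$ have component $\varepsilon(x)$ at each $N'\supset N$ with $N'/N$ simple, and all other components zero.

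We check that $\theta$ commutes with a map $\phi\colon U\to U'$. If \eqref{eq:inj} is not an isomorphism for $N$, then $\phi x=0$ and $\phi\,\varepsilon(x)=0$, so both composites vanish. If it is an isomorphism, then it is one for every $N'\supset N$ as well. Moreover, $\phi_*$ is then a bijection between the subfunctors containing $N$ and those containing $\phi_*N$. So the two composites agree.

The component of $\theta(z)$ at $N_1$ is $\varepsilon(\sum_{N\subset N_1}x_N)$, which is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Assume by induction that $\cK_{n-1}=\cF_{n-1}$. The category $\cF_n/\cF_{n-1}\simeq\cA_n$ is locally finite, so $\cF_n\subseteq\cK_n$. Since $\cF_n$ is localising, the reverse inclusion will follow once we show that every simple object of $\cF/\cF_{n-1}$ comes from $\cF_n$.

Such an object is represented by a finitely generated functor $T$. Let $m\ge n$ be minimal with $T\in\cF_m$, and suppose that $m>n$. By Theorem \ref{thm:equiv}, $T$ is isomorphic modulo $\cF_{m-1}$ to $\omega X$ for a non-zero $X\in\cA_m$. By Lemma \ref{lem:tf}, this isomorphism is represented by a non-zero morphism from a subfunctor of $T$ to $\omega X$. Let $T_1$ be its image, and choose $\theta$ for $T_1$ as in Lemma \ref{lem:down}.

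By Lemma \ref{lem:tf}, $T_1\notin\cF_{m-1}$ and $\theta(T_1)\notin\cF_{m-2}$. On the other hand $\theta(T_1)\in\cF_{m-1}$, so the kernel of $\theta|_{T_1}$ is not in $\cF_{m-1}$. Thus neither the kernel nor the image of $\theta|_{T_1}$ lies in $\cF_{n-1}$. As $T_1$ is a subquotient of $T$, this contradicts the simplicity of $T$ in $\cF/\cF_{n-1}$.

Finally, let $n=\len F$. The functor $KF$ lies in $\cF_n$. By \eqref{eq:rank} it has a non-zero quotient $\omega X_n$, which is not in $\cF_{n-1}$.
\end{proof}

\begin{corollary}\label{cor:critical}
If $X\in\cA_n$ is simple, then $\omega X$ is critical of Krull dimension $n$.
\end{corollary}

\begin{proof}
Combine Lemmas \ref{lem:tf} and \ref{lem:isolate} with Theorem \ref{thm:B}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The first assertion follows from Corollary \ref{cor:critical} and Proposition \ref{prop:AF}(4).

Let $T$ be critical of Krull dimension $n$. It has no non-zero subfunctor in $\cF_{n-1}$, since otherwise it would be an extension of two objects of $\cF_{n-1}$. Also, it is simple modulo $\cF_{n-1}$. So it is isomorphic there to $\omega X$ for a unique simple $X\in\cA_n$. The isomorphism is represented by a morphism from a non-zero subfunctor of $T$ to $\omega X$. Its kernel lies in $\cF_{n-1}$, so it is injective. Conversely, two critical functors with a common non-zero subfunctor have the same Krull dimension $n$ and are isomorphic modulo $\cF_{n-1}$. This proves uniqueness.

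For the last assertion, Corollary \ref{cor:noeth} reduces us to finding a critical subfunctor in any non-zero $T$. Take $n$ minimal such that $T$ has a non-zero subfunctor in $\cF_n$. As $\cF_n/\cF_{n-1}$ is locally finite, $T$ has a finitely generated subfunctor that is simple in this quotient category. By the minimality of $n$, that subfunctor is critical.
\end{proof}

\section{Dimensions and a proof of Theorem \ref{thm:D}}

The field $K$ is again arbitrary. We first compute the dimensions of the building blocks.

\begin{lemma}\label{lem:dim}
Let $X\in\cA_F$ have finite length. There is a polynomial $f\in\Q[a_1,\dots,a_k]$, non-zero if $X\ne0$, such that for all $M=\bigoplus M_i^{a_i}$
\[
\dim\omega X(M)=\frac{f(a_1,\dots,a_k)}{|\Aut(F)|}\sum_{G\subseteq F}\mu(G,F)\,|G(M)| .
\]
Here $\mu$ is the M\"obius function of the lattice of subfunctors of $F$.
\end{lemma}

\begin{proof}
Every element of $F(M)$ generates a unique subfunctor of $F$. By M\"obius inversion, the sum is the number of surjections $h_M\to F$. Dividing by $|\Aut(F)|$ gives the number of $N\subseteq h_M$ of cotype $F$.

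If $M\cong Q\oplus V$, then each of the objects $(M,N)$ is isomorphic to $\wh V$. By Proposition \ref{prop:AF}(1) and Lemma \ref{lem:poly}, $\dim X(\wh V)$ is a polynomial in the multiplicities of $V$, and hence in the $a_i$. Call it $f$. If $Q$ is not a direct summand of $M$, there is no such $N$ and both sides vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
We use induction on $n$. The functor $T$ is noetherian, so by Theorem \ref{thm:equiv} it is isomorphic modulo $\cF_{n-1}$ to $\omega X$ for a noetherian $X\in\cA_n$. Such an $X$ has finite length. Represent the isomorphism by $u\colon T'\to\omega X$, where $T'\subseteq T$. The functors $T/T'$, $\ker u$ and $\operatorname{coker}u$ lie in $\cF_{n-1}$, and they are finitely generated by Corollary \ref{cor:noeth}. For every $M$,
\[
\dim T(M)=\dim\omega X(M)+\dim(T/T')(M)+\dim(\ker u)(M)-\dim(\operatorname{coker}u)(M).
\]
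Apply Lemma \ref{lem:dim} to the first term and the induction hypothesis to the others.
\end{proof}

\section{Examples}

\subsection{Finite fields}\label{ex:fields}
Let $R=K=\F_q$ and let $\C$ be the category of finite dimensional vector spaces. There is one object of $\Cp$ of each length $n$, namely $F=\Hom(\F_q^n,-)$. The subfunctors of $h_V$ of cotype $F$ are the $\Hom(V/u,-)$, where $u\subseteq V$ has dimension $n$. So $\cG_F$ is the Grassmannian category of \cite{D1}. Its objects are the pairs $(V,u)$, and its morphisms are the linear maps carrying $u$ onto $u'$. Theorems \ref{thm:A} and \ref{thm:B} give Djament's conjecture.

\begin{corollary}
For all $q$ and $n$, the functor $\omega$ is an equivalence from the category of locally finite functors on the $n$-th Grassmannian category to $\cK_n/\cK_{n-1}$.
\end{corollary}

For an irreducible representation $\rho$ of $\GL_n(\F_q)$, the functor $\rho\boxtimes K$ is simple, and its image under $\omega$ is the Powell functor $K\Inj(\F_q^n,-)\ot_{\GL_n(\F_q)}\rho$. Corollary \ref{cor:critical} is then Powell's conjecture, which is stated in dual form in \cite{P1}.

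\begin{corollary}
The functor $K\Inj(\F_q^n,-)\ot_{\GL_n(\F_q)}\rho$ has Krull dimension $n$, and all its proper quotients have smaller Krull dimension.
\end{corollary}

The proof of Theorem \ref{thm:D} shows that a finitely generated $T$ of Krull dimension $n\geq0$ satisfies
\[
\dim T(\F_q^d)=\sum_{j=0}^nf_j(d)\,q^{jd}\quad\text{for all } d\geq0,\qquad f_n\ne0 .
\]
So the Krull dimension of $T$ is the growth rate $\lim_{d\to\infty}\frac1d\log_q\dim T(\F_q^d)$. In particular, it is additive on tensor products of non-zero finitely generated functors.

\subsection{Inclusion matrices}\label{ex:incidence}
For $1\le r<s$, let $W_{r,s}(d)$ be the $0$--$1$ matrix of inclusions between the $r$-dimensional and the $s$-dimensional subspaces of $\F_q^d$. For $r=1$ its rank modulo $p$ is given by Hamada's formula \cite{Ha}. For general $r$ we obtain the shape of the answer, though not its coefficients.

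\begin{corollary}
There are polynomials $f_0,\dots,f_{r-1}\in\Q[d]$, depending on $q$, $r$ and $s$, such that for all $d\ge0$
\[
\operatorname{rank}_{\F_p}W_{r,s}(d)=\binom dr_{\!q}-\sum_{j=0}^{r-1}f_j(d)\,q^{jd}.
\]
\end{corollary}

\begin{proof}
Let $K=\F_p$, and let $K\Gr_n$ be the image under $\omega$ of the constant functor on the $n$-th Grassmannian category. The matrices $W_{r,s}(d)$ define maps $K\Gr_s(V)\to K\Gr_r(V)$, sending $[u]$ to the sum of the $r$-dimensional subspaces of $u$.

These maps are natural. This is clear for a linear map $\phi$ that is injective on $u$. If instead $\phi|_u$ has a kernel of dimension $c>0$, then each $r$-dimensional subspace of $\phi(u)$ has $q^{rc}\equiv0$ lifts to $u$, so both composites vanish.

The image is a non-zero subfunctor of the critical functor $K\Gr_r$. Hence the cokernel lies in $\cF_{r-1}$, and Theorem \ref{thm:D} applies to it.
\end{proof}

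\subsection{The Grassmann representations of $\GL_d(\oo_\ell)$}
Let $R=\oo_\ell$ be the quotient of length $\ell$ of a discrete valuation ring with finite residue field, and let $\C$ consist of the free modules. Then $\Cp$ is the category of finite $\oo_\ell$-modules, and the subfunctors of $h_V$ correspond by duality to the submodules of $V$. If $F$ has type $\lambda$, the image under $\omega$ of the constant functor on $\cG_F$ is $K\Gr(\lambda)$. Its value at $\oo_\ell^d$ is the permutation representation of $\GL_d(\oo_\ell)$ on the submodules of type $\lambda$.

In characteristic zero these representations have bounded length as $d$ grows; their decomposition is studied in \cite{BO,CMO}. In characteristic $p$, the functor $K\Gr(\lambda)$ is critical of Krull dimension $|\lambda|$, and
\[
K\Gr(\lambda)\leadsto(F,\mathbf 1,K).
\]
By Theorem \ref{thm:B}, the $n$-th tensor power of the tautological representation $M\mapsto KM$ has Krull dimension $n\ell$.

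\appendix
\section{Background on polynomial functors and quotient categories}\label{app}

A functor $L\in\cF$ has degree at most $m$ if $I_{h_V}^{m+1}$ kills $L(V)$ for all $V$. Equivalently, its cross effects $\operatorname{cr}_jL$ vanish for $j>m$ \cite[\S9]{EM}. The value of $L$ on a direct sum is the direct sum of the cross effects evaluated on all subfamilies of the summands. Subquotients and tensor products of polynomial functors are polynomial.

\begin{lemma}\label{lem:poly}\quad
\begin{enumerate}
\item A finite functor $L$ has finite length, and $\dim L(\bigoplus M_i^{a_i})$ is a polynomial in $a_1,\dots,a_k\geq0$.
\item For $B\in\Cp$, the functors $\ii_B^c/\ii_B^{c+1}$ and $H_i(B,K)$ are finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $L$ have degree at most $m$. The decomposition into cross effects expresses the dimension as a linear combination of the products $\prod_i\binom{a_i}{c_i}$ with $\sum c_i\le m$. It also shows that a non-zero subquotient of $L$ is non-zero on $(\bigoplus M_i)^m$. So the length of $L$ is at most the dimension of its value there.

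(2) The first functor is a quotient of the $c$-th tensor power of the additive functor $K\ot_{\mathbb Z}B$. By the K\"unneth formula, $\operatorname{cr}_jH_i(B,K)$ is the degree $i$ part of a tensor product of $j$ reduced homologies. It therefore vanishes for $j>i$.
\end{proof}

We use the following facts from \cite[Chapter III]{Ga}. Let $\mathcal T$ be a localising subcategory of a Grothendieck category, that is, a Serre subcategory closed under direct sums. The quotient functor is exact and commutes with direct sums. Every subobject of the image of $T$ is the image of a subobject of $T$. A morphism from $T$ to $U$ in the quotient category is represented by a morphism $T'\to U/U'$, where $T/T'$ and $U'$ lie in $\mathcal T$. It is invertible if and only if the kernel and the cokernel of this representative lie in $\mathcal T$.

\end{document}
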